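\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\OOO}{{\mathscr O}}
\newcommand{\XXX}{{\mathscr X}}
\newcommand{\YYY}{{\mathscr Y}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\bb}{{\mathfrak b}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}

\begin{document}

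\title{Manin symbols and isogenies of prime power degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11G05, 11F67, 11F33, 11G18}
\keywords{Isogenies, torsion of elliptic curves, Manin symbols, Iwasawa algebras}

\begin{abstract}
Let $p\geq5$ be a prime. We prove that if an elliptic curve without complex multiplication, over a number field of degree $d$ that is at most tamely ramified at $p$, has a rational cyclic subgroup of order $p^n$, then $p^n=O_p(d)$. The exponent of $d$ is best possible. The same bound holds for the $p$-primary torsion, and over arbitrary number fields we obtain $p^n=O_p(d^5)$. The proof turns a divisor on the ordinary locus into a Hecke operator, and studies its action on Manin symbols with coefficients in the Iwasawa algebra of $PGL_2(\ZZ_p)$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{}
Let $p$ be a prime, let $K$ be a number field of degree $d$, and let $E/K$ be an elliptic curve without complex multiplication (CM) over $\Qb$. Suppose that $E$ has a $K$-rational cyclic subgroup of order $p^n$. By work going back to Manin \cite{Manin69}, $n$ is bounded in terms of $p$ and $K$. It is even bounded in terms of $p$ and $d$ \cite{Frey,CT}, but the proof rests on Faltings' theorem and gives no rate of growth in $d$. Since $X_0(p^n)$ has infinitely many points of degree $O(p^n)$, the best one can hope for is that $p^n$ is bounded \emph{linearly} in $d$. The same question arises for torsion points. There the general bounds of Merel and Parent \cite{Merel96,Parent} are exponential in $d$, while Hindry and Silverman \cite{HS} obtain $O(d\log d)$ when $j(E)$ is integral.

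\subsection{}
We prove the linear bound for every prime $p\geq5$ and every number field that is at most tamely ramified at $p$. More precisely, let $w$ be the largest power of $p$ dividing the ramification index of some place of $K$ above $p$. Our main result (Theorem~\ref{main}) is that
\[
p^n\leq C_p\,w^4d,
\]
where $C_p$ depends only on $p$. For $w=1$ this is sharp up to the constant (Remark~\ref{sharp}), and it implies $\#E(K)[p^\infty]=O_p(d)$ (Corollary~\ref{torsion}). For arbitrary $K$ it gives the polynomial bound $p^n\leq C_pd^5$. We do not obtain a linear bound when the wild ramification is unbounded, and we do not make $C_p$ explicit.

\subsection{}
A point of degree $d$ on $X_0(p^n)$ gives a rational divisor, whose $p$-adic logarithm vanishes against every newform $f$ with $L(f,1)\neq0$. We show that these forms are too many for a divisor of small degree. The difficulty is that we have no list of the even forms with $L(f,1)=0$.

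In \S\ref{symbols} we introduce a module $H$ of Manin symbols over the Iwasawa algebra $\Lambda$ of $PGL_2(\ZZ_p)$, together with its Hecke algebra $\TT$. We show that an element of $\Lambda$ that kills certain principal series representations is highly nilpotent modulo $p$ (Proposition~\ref{deep}). In \S\ref{ordinary} we attach an operator $t_Z\in\TT$ to a divisor $Z$ on the ordinary locus. Its eigenvalues are the logarithms of $Z$. If $Z$ has few points, then $t_Z$, suitably normalized, is not divisible by $p$ as an endomorphism of the Jacobian (Proposition~\ref{primitive}).

In \S\ref{vanishing} we use the winding element and Heegner points to show that the even forms with $L(f,1)=0$ account for only a torsion quotient of $H$ (Proposition~\ref{small}). This lets us disregard them, and the two preceding sections then give Theorem~\ref{key}. In \S\ref{isogenies} we deduce the main theorem by examining the isogeny at the places above $p$.

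The use of quotients of rank zero is due to Mazur, Kamienny and Merel \cite{Mazur,Merel96}. The module $H$ is a version of Emerton's completed cohomology \cite{Emerton}, and Calegari and Emerton \cite{CE} used torsion Iwasawa modules to bound multiplicities of automorphic forms. The expression of logarithms of Heegner points as values of $p$-adic modular forms comes from \cite{BDP,KrizLi}. A Galois-theoretic reason for the locus $L(f,1)=0$ to behave like a closed subset in self-dual families is the sign decomposition of \cite{BKNO}, although we do not need it.

\section{Manin symbols over the Iwasawa algebra}\label{symbols}

\subsection{}
Fix a prime $p\geq5$ and embeddings of $\Qb$ into $\CC$ and $\Qb_p$. By a \emph{newform} we mean a normalized newform of weight two, trivial character and $p$-power level. The letter $\ell$ denotes a prime different from $p$.

Let $G=PGL_2(\ZZ_p)$ and $G_m=PGL_2(\ZZ/p^m)$. Let $G(m)$ be the kernel of $G\to G_m$, and let $T\subset G$ be the diagonal torus. Put $\Lambda=\ZZ_p[[G]]$ and $\Omega=\Lambda/p\Lambda$. The group $G(1)$ is uniform of dimension three, so $\Lambda_1=\ZZ_p[[G(1)]]$ is a Noetherian domain \cite[Chapter 7]{DDMS}.

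Let $\Gamma=PGL_2(\ZZ)$, and let $\mathscr D$ be the group of degree zero divisors on $\PP^1(\QQ)$. For a right $\Lambda$-module $W$ we set
\[
M(W)=W\otimes_{\ZZ[\Gamma]}\mathscr D,\qquad
T_\ell(v\otimes\delta)=\sum_{A}vA\otimes A^{-1}\delta ,
\]
where $A$ runs over the integer matrices of determinant $\ell$ modulo right multiplication by $SL_2(\ZZ)$. Then $H=M(\Lambda)$ is a left $\Lambda$-module, the $T_\ell$ are $\Lambda$-linear, and $M(W)=W\otimes_\Lambda H$.

Consider the elements $\varepsilon\colon z\mapsto-z$, $\rho\colon z\mapsto1/z$ and $\gamma\colon z\mapsto1/(1-z)$ of $\Gamma$. By Manin's theorem \cite{Manin72}, $H$ is generated by $x_0=1\otimes\{0,\infty\}$, with defining relations
\begin{equation}\label{manin}
(1-\varepsilon)x_0=(1+\rho)x_0=(1+\gamma+\gamma^2)x_0=0 .
\end{equation}
A $\Lambda$-linear map $\nu\colon H\to\Lambda$ induces maps $\nu_W\colon M(W)\to W$, given by $v\otimes x\mapsto v\,\nu(x)$.

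\begin{lemma}\label{embed}
There is a $\Lambda$-linear map $H\to\Lambda^r$ that is injective modulo $p$.
\end{lemma}

\begin{proof}
The elements $e=(1+\varepsilon)(1-\rho)/4$ and $e'=(1+\gamma+\gamma^2)(1-\rho)/6$ are idempotents. By \eqref{manin}, $H$ is the cokernel of $\Lambda e'\to\Lambda e$, $x\mapsto xe$. This map is the $\Lambda$-dual of $e\Lambda\to e'\Lambda$, $y\mapsto e'y$. The cokernel $N$ of the latter has a generator on which $\gamma,\rho,\varepsilon$ act by $1,-1,-1$. These elements generate $\Gamma$, whose closure is open in $G$. Hence $N$ is finitely generated over $\ZZ_p$, and so $\Ext^i_\Lambda(N,\Lambda)=0$ for $i<3=\dim G$ \cite{Venjakob}.

Now extend $e\Lambda\to e'\Lambda$ to a resolution of $N$ using finite free modules, and dualize. This exhibits $H$ as the kernel of a map $\Lambda^r\to\Lambda^{r'}$. In particular $\Lambda^r/H$ has no $p$-torsion.
\end{proof}

\subsection{}\label{ES}
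We need three standard instances of the Eichler--Shimura isomorphism; see \cite{Manin72,Merel94}.

(a) The module $M(\ZZ_p[T\backslash G_m])$ is the plus part of $H_1(X_0(p^{2m}),\mathrm{cusps};\ZZ_p)$, and $T\otimes x_0$ is the winding element $\{0,\infty\}$. Indeed, $\Gamma$ is transitive on $T\backslash G_m$, and $z\mapsto z/p^m$ conjugates the stabilizer of $T$ to the group generated by $\Gamma_0(p^{2m})$ and $\varepsilon$.

(b) The $T_\ell$ act semisimply on $M(\Qb_p[G_m])$. This space is the sum of a cuspidal part $\bigoplus_f\pi_f^{G(m)}$ and an Eisenstein part. Here $f$ runs over the newforms, and $\pi_f$ is the local representation of $f$ at $p$. On the Eisenstein part $T_\ell$ has eigenvalues $\ell\chi(\ell)+\chi(\ell)^{-1}$, for characters $\chi$ modulo $p^m$.

(c) Let $V_j$ be the module of binary forms of degree $2j$ over $\ZZ_p$, with
\[
(Pg)(X,Y)=(ad-bc)^{-j}P(aX+bY,cX+dY),\qquad g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right).
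\]
If $j$ is odd, then $M(V_j)\otimes\Qb_p$ is a sum of lines indexed by the normalized cuspidal eigenforms $f$ of level one and weight $2j+2$. There is no boundary part, because $\varepsilon$ acts on it by $(-1)^j$. On the line of $f$ the operator $T_\ell$ acts by $\ell^{-j}a_\ell(f)$. The component of $(XY)^j\otimes x_0$ on this line is nonzero exactly when $\int_0^{i\infty}f(z)z^j\,dz\neq0$, that is, when $L(f,j+1)\neq0$.

\subsection{}
Let $\TT$ be the closed $\ZZ_p$-subalgebra of $\End_\Lambda(H)\times\ZZ_p[[\ZZ_p^\times]]$ generated by the pairs $(T_\ell,\ \ell[\ell]+[\ell]^{-1})$. It is compact and commutative, and it acts continuously on the spaces of \S\ref{ES}. Each cusp form $f$ occurring there defines a character $t\mapsto t(f)$ of $\TT$, and distinct forms give distinct characters. By (a) and compactness, $\TT$ maps onto the $\ZZ_p$-span of the operators $T_k$, $p\nmid k$, on $S_2(\Gamma_0(p^n))$, for every $n$.

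Let $I\subset\TT$ be the ideal of elements that have zero second coordinate and vanish at the newforms of level $p$. It kills the Eisenstein parts in (b).

\begin{lemma}\label{noneis}
Let $f$ be a newform of level at least $p^2$, or a form as in \S\ref{ES}(c). Then $s(f)\neq0$ for some $s\in I$.
\end{lemma}

\begin{proof}
There are finitely many newforms of level $p$, and their characters differ from that of $f$. So it suffices to show that the character of $f$ does not factor through the second projection.

If $\ell$ topologically generates $\ZZ_p^\times$, then $[\ell]$ is a root of $\ell X^2-T_\ell X+1$. Thus $\ZZ_p[[\ZZ_p^\times]]$ is finite over the image of $\TT$. Every character of this image therefore has the form $T_\ell\mapsto\ell\chi(\ell)+\chi(\ell)^{-1}$, with $\chi$ a continuous character of $\ZZ_p^\times$. For $f$ this would contradict the irreducibility of its $p$-adic Galois representation \cite{Ribet}.
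\end{proof}

\begin{lemma}\label{odd}
If $\mu\in\Lambda$ annihilates $V_j$ for all odd $j$, then $\mu=0$.
\end{lemma}

\begin{proof}
The form $Q=X^{p^2}Y-XY^{p^2}$ lies in $V_i$ with $i=(p^2+1)/2$ odd, and it is $G$-invariant modulo $p$. Hence $Q^{p^r}$ is invariant modulo $p^{r+1}$. If $j$ is even and $P\in V_j$, then
\[
0=(PQ^{p^r})\mu\equiv(P\mu)\,Q^{p^r}\pmod{p^{r+1}}
\]
for all $r$, so that $P\mu=0$. Thus the measure $\mu$ kills the matrix coefficients of all the $V_j$. These span the regular functions on $PGL_2$, which are dense in the continuous functions on $G$.
\end{proof}

\subsection{}
Let $m\geq2$, and let $\Psi_m$ be the set of odd Dirichlet characters of conductor $p^m$. For $\psi\in\Psi_m$, let $\sigma_\psi$ be the representation of $G_m$ over $\Qb_p$ induced from the character $\psi(a/d)$ of the upper triangular subgroup. As $\psi^2$ also has conductor $p^m$, this representation is irreducible of dimension $(p+1)p^{m-1}$, and it determines $\psi$ up to inversion. There are $(p-1)^2p^{m-2}/4$ such representations up to isomorphism, and $|G_m|=(p^2-1)p^{3m-2}$. Summing over the isomorphism classes, we find
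\begin{equation}\label{plancherel}
\sum(\dim\sigma_\psi)^2=\frac{p^2-1}{4p^2}\,|G_m|>\frac15\,|G_m| .
\end{equation}

\begin{lemma}\label{types}
For $\psi\in\Psi_m$, every newform occurring in $M(\sigma_\psi)$ has level $p^{2m}$ and root number $+1$.
\end{lemma}

\begin{proof}
If $f$ occurs, then $\pi_f$ contains $\sigma_\psi$ by \S\ref{ES}(b). A twist of $\pi_f$ by an extension of $\psi^{\pm1}$ then has conductor at most $p^m$, while its central character has conductor $p^m$. Such a representation is a principal series with one unramified character. Hence $\pi_f=\pi(\chi,\chi^{-1})$, where $\chi$ restricts to $\psi^{\pm1}$ on $\ZZ_p^\times$. Its conductor is $p^{2m}$ and its local root number is $\chi(-1)=-1$; see \cite{Schmidt} for these local facts. The root number at infinity is also $-1$.
\end{proof}

\subsection{}\label{graded}
Let $\mm$ be the kernel of $\Omega\to\FF_p[G_1]$. By \cite[Theorem 7.24]{DDMS}, the graded ring of the $\mm$-adic filtration is the skew group ring
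\[
\gr\Omega=\FF_p[x,y,z]\rtimes G_1 .
\]
Here $G_1$ acts on the linear forms by the adjoint representation, which is faithful. With $P=p^{m-1}$, the graded ideal attached to the kernel of $\Omega\to\FF_p[G_m]$ is generated by $x^P,y^P,z^P$. In particular this kernel contains $\mm^{3P}$. We call the degree of the leading term of a nonzero element of $\Omega$ its \emph{order}.

\begin{proposition}\label{deep}
Suppose that $\mu\in\Lambda$ annihilates $\sigma_\psi$ for all $\psi\in\Psi_m$. Then the image of $\mu$ in $\Omega$ is zero or has order at least $p^{m-1}/5-p^3$.
\end{proposition}

\begin{proof}
Let $J\subset\Omega$ be the image of the two-sided ideal of all such $\mu$. The quotient of $\Lambda$ by that ideal is free over $\ZZ_p$, and it spans $\prod\End(\sigma_\psi)$. So \eqref{plancherel} gives $\dim\Omega/J>|G_1|P^3/5$.

Let $a=\sum_{g\in G_1}a_g\,g$ be a nonzero element of $\gr J$ of degree $r$. After multiplying by a group element we may assume $a_1\neq0$. Given $g\neq1$, choose a linear form $u$ with $g(u)\neq u$. Replacing $a$ by $g(u)a-au$ multiplies each coefficient $a_{h}$ by $g(u)-h(u)$. This kills $a_g$ and keeps $a_1$ nonzero. After fewer than $|G_1|<p^3$ steps we obtain a nonzero polynomial in $\gr J$, of degree $r'<r+p^3$.

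At most $r'P^2$ monomials with all exponents less than $P$ fail to be divisible by the leading monomial of this polynomial. Since $\gr J$ also contains $x^P,y^P,z^P$, we get $\dim\Omega/J\leq|G_1|r'P^2$. Hence $r'>P/5$.
\end{proof}

\section{Divisors on the ordinary locus}\label{ordinary}

\subsection{}
We begin with some facts from \cite{Katz,Serre73,Serre76}. Let $\OOO$ be the affinoid obtained from the projective $j$-line over $\QQ_p$ by removing the supersingular residue discs. Let $V$ be its ring of functions of norm at most one. This is the ring of $p$-adic modular forms of weight zero with integral $q$-expansion.

An elliptic curve $E$ with $j(E)\in\OOO$ has a canonical subgroup $C_n$ of order $p^n$, namely the $p^n$-torsion of the formal group of a semistable model. The map $s_n\colon E\mapsto(E,C_n)$ identifies $\OOO$ with the component of the ordinary locus of $X_0(p^n)$ that contains $\infty$. The map $\varphi\colon E\mapsto E/C_1$ is a finite endomorphism of $\OOO$ of degree $p$ lifting Frobenius. On $q$-expansions $\varphi^*$ is $q\mapsto q^p$, and $p^{-1}\varphi_*$ is $U_p$. For $h=\sum a_kq^k\in V$ we put
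\[
h^\flat=h-p^{-1}\varphi^*\varphi_*h=\sum_{p\nmid k}a_kq^k\in V .
\]
For $f=\sum a_kq^k\in S_2(\Gamma_0(p^n),\QQ_p)$, the series
\[
F_f=\sum_{p\nmid k}\frac{a_k}{k}\,q^k
\]
lies in $V[1/p]$. We extend this notation linearly to forms over $\Qb_p$.

By a \emph{divisor on $\OOO$} we mean a finite $\QQ$-linear combination $Z$ of points of $\OOO(\Qb_p)$ that is invariant under $\mathrm{Gal}(\Qb_p/\QQ_p)$. It defines a functional $h\mapsto Z(h)$ on $V$, which determines $Z$. We put $Z^\flat=Z-p^{-1}\varphi^*\varphi_*Z$, so that $Z^\flat(h)=Z(h^\flat)$.

\begin{proposition}\label{operator}
If $Z^\flat(V)\subset\ZZ_p$, then there is $t_Z\in\TT$ such that $a_1(t_Zf)=Z(F_f)$ for all $n$ and all $f\in S_2(\Gamma_0(p^n))$. In particular $t_Z(f)=Z(F_f)$ for every newform $f$.
\end{proposition}

\begin{proof}
We have $Z(F_f)=Z^\flat(F_f)$, so $|Z(F_f)|\leq\max_{p\nmid k}|a_k(f)|$ on $S_2(\Gamma_0(p^n),\QQ_p)$. By duality, the functional $f\mapsto Z(F_f)$ is a $\ZZ_p$-linear combination of the functionals $a_k(f)=a_1(T_kf)$ with $p\nmid k$. This gives an operator at each level. These operators are determined by their eigenvalues, so they are compatible as $n$ varies. They lift to $\TT$ by compactness.
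\end{proof}

\subsection{}\label{model}
Let $n\geq2$, and let $\XXX$ be the normalization of the $j$-line over $\ZZ_p$ in $X_0(p^n)$. We recall its structure from \cite[Theorems 6.6.1 and 13.4.7]{KM}. The components of the special fiber are indexed by the pairs $(a,b)$ of nonnegative integers with $a+b=n$, and they meet only at the supersingular points. The component $(n,0)$ contains $\infty$, has multiplicity one, and maps isomorphically to the $j$-line. The deformation ring $R$ of the moduli problem at a supersingular point is regular of dimension two, and
\begin{equation}\label{KM}
R/pR\simeq\overline\FF_p[[x,y]]\Big/\Bigl(\prod_{a+b=n}g_{a,b}^{\,c_{\min(a,b)}}\Bigr),\qquad
g_{a,b}=\begin{cases}x^{p^{a-b}}-y&\text{if }a\geq b,\\ x-y^{p^{b-a}}&\text{if }a\leq b.\end{cases}
\end{equation}
Here $c_0=1$, and $c_i=p^i-p^{i-1}$ for $i\geq1$.

For $f\in S_2(\Gamma_0(p^n))$, let $\log_f\colon J_0(p^n)(\Qb_p)\to\Qb_p$ be the logarithm attached to the differential $f\,dq/q$. The following formula is known (cf.\ \cite{KrizLi}), and its proof is short.

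\begin{proposition}\label{log}
Let $f$ be a newform of level $p^n$ with $n\geq2$. Then $\log_f(s_n(y)-\infty)=F_f(y)$ for all $y\in\OOO(\Qb_p)$.
\end{proposition}

\begin{proof}
The smooth locus of $\XXX$ maps to the N\'eron model, so the left side is analytic on each residue disc of $\OOO$. Since $U_pf=0$, both sides have differential $f\,dq/q$. Their difference is therefore constant on each disc.

The correspondence $U_p$ takes $s_n(y)$ to $s_n(\varphi^*y)$ and $\infty$ to $p\cdot\infty$. Hence both sides sum to zero over every fiber of $\varphi$. Each residue disc contains a whole fiber, so the constants vanish.
\end{proof}

\begin{proposition}\label{primitive}
Let $n\geq3$. Suppose that $Z^\flat(V)=\ZZ_p$, and that the support of $Z$ has at most $p^{n-3}/6$ points. Then $t_Z$ does not annihilate $J_0(p^n)[p]$.
\end{proposition}

\begin{proof}
Let $r$ be the number of points in the support of $Z^\flat$. Then $r+1\leq2r\leq p^{n-2}/3$.

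We first detect $Z^\flat$ on a function with small poles. Let $S\in\ZZ_p[j]$ be a monic lift of the supersingular polynomial, and let $\kappa\geq1$ be its degree. The closure of the support of $Z^\flat$ in $\PP^1_{\ZZ_p}$ is a relative divisor of degree $r$, disjoint from $S=0$. As $H^1(\PP^1,\mathcal O(r\kappa-r))=0$, every function on this divisor is the restriction of a quotient $P/S^r$, with $P\in\ZZ_p[j]$ of degree at most $r\kappa$. So some such quotient $h$ has $Z^\flat(h)=1$. Modulo $p$, the differential $dh$ has poles only at the supersingular points, of order at most $r+1$.

Next we lift $dh$ to a cusp form. Let $C$ and $C'$ be the reduced components $(n,0)$ and $(n-1,1)$. Let $\YYY$ be their reduced union and $B$ their scheme-theoretic intersection. In \eqref{KM} the corresponding branches meet with multiplicity $p^{n-2}$. On the first branch, a local parameter of the $j$-line vanishes to order at most three. Hence $B$ has multiplicity at least $p^{n-2}/3$ at each supersingular point of $C$, and $dh\in H^0(C,\omega_C(B))$.

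The sequence $0\to\mathcal O_C(-B)\to\mathcal O_\YYY\to\mathcal O_{C'}\to0$ is exact on global sections. By Serre duality, $H^0(\YYY,\omega_\YYY)$ therefore maps onto $H^0(C,\omega_C(B))$. Moreover $\omega_\YYY$ is a subsheaf of the dualizing sheaf of the special fiber. Since $\XXX$ is normal and has a component of multiplicity one, it is cohomologically flat \cite[Th\'eor\`eme 7.2.1]{Raynaud}. Thus sections of this dualizing sheaf lift to $\XXX$. We obtain $f\,dq/q\in H^0(\XXX,\omega_{\XXX/\ZZ_p})$ with $f\equiv q\,dh/dq\pmod p$. Then $F_f\equiv h^\flat\pmod{pV}$, and so
\begin{equation}\label{unit}
a_1(t_Zf)=Z^\flat(F_f)\equiv Z^\flat(h^\flat)=1\pmod p .
\end{equation}

Because $p\geq5$, the surface $\XXX$ has rational singularities, and $H^0(\XXX,\omega_{\XXX/\ZZ_p})$ is the lattice of N\'eron differentials of $J_0(p^n)$ \cite[\S6]{CNS}. If $t_Z$ killed $J_0(p^n)[p]$, then $t_Z/p$ would lie in $\End_\QQ(J_0(p^n))\otimes\ZZ_p$, and would preserve this lattice. The forms in the lattice have integral $q$-expansions, so this contradicts \eqref{unit}.
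\end{proof}

\section{Even forms with vanishing central value}\label{vanishing}

\subsection{}
Our first goal is to show that even newforms with $L(f,1)=0$ are rare. We start from forms of level one, where the question can be settled modulo $2$. The reduction modulo $2$ of half-integral weight forms, restricted to a progression modulo $8$, is also applied to central values in \cite{Prop}. We give a complete proof of the statement that we need.

\begin{lemma}\label{levelone}
Let $f$ be a cuspidal eigenform of level one and weight $2\kappa$, with $\kappa$ even. Then $L(f,\kappa)\neq0$.
\end{lemma}

\begin{proof}
Let $\sum c(n)q^n$ be the corresponding eigenform in Kohnen's plus space of weight $\kappa+1/2$, taken with algebraic coefficients. For a fundamental discriminant $D>0$, the coefficient $c(D)$ vanishes exactly when $L(f\otimes\chi_D,\kappa)$ does \cite{KZ}. By \cite[Theorem B]{FH} we have $c(D)\neq0$ for some $D\equiv1\pmod 8$. Hence
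\[
g=\sum_{n\equiv1\ (8)}c(n)q^n
\]
is a nonzero cusp form on $\Gamma_0(256)$. Scale it to be integral, with nonzero reduction $\bar g$, at a prime above $2$.

The product $g\cdot(\sum_{n\in\ZZ}q^{n^2})^3$ has even weight, trivial character and $2$-power level. So it is a $2$-adic modular form \cite[Th\'eor\`eme 5.4]{Serre76}, and $\bar g$ is a polynomial in the discriminant form $\Delta$. Only odd powers occur, since $\bar g$ has only odd exponents.

For an odd prime $l$ the eigenvalue $a_l(f)$ reduces to zero, because $T_l$ is nilpotent on forms of level one modulo $2$. The Hecke relation in half-integral weight thus reads
\[
c(l^2n)+\Bigl(\frac nl\Bigr)c(n)+c(n/l^2)\equiv0 .
\]
For $n\equiv1\pmod8$ the left side is the $n$th coefficient of $T_l^2\bar g$, where $T_l$ is the operator of integral weight. The other coefficients of $T_l^2\bar g$ vanish trivially. Thus $T_3^2\bar g=T_5^2\bar g=0$.

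By \cite{NS}, the common kernel of $T_3$ and $T_5$ on the span of the odd powers of $\Delta$ is spanned by $\Delta$. The form $T_3T_5\bar g$ lies in this kernel, and its exponents are $7$ modulo $8$, so it is zero. Then $T_3\bar g$ and $T_5\bar g$ lie in the kernel, and they vanish for the same reason. Therefore $\bar g$ is a nonzero multiple of $\Delta$, and $c(1)\neq0$.
\end{proof}

\begin{definition}
A newform $f$ is \emph{exceptional} if it has level at least $p^2$ and root number $+1$, and $L(f,1)=0$. Let $\bb\subset\TT$ be the ideal of those elements of $I$ that vanish at all exceptional newforms.
\end{definition}

\begin{proposition}\label{heegner}
Let $g$ be a newform of level at least $p^2$ with $L(g,1)\neq0$. Then $b(g)\neq0$ for some $b\in\bb$.
\end{proposition}

\begin{proof}
By \cite[Theorem B]{FH} there is an imaginary quadratic field $F$, in which $2$ and $p$ split, such that $L(g/F,s)$ has a simple zero at $s=1$. Let $Z$ be the sum of the $j$-invariants with CM by the ring of integers of $F$. This is a divisor on $\OOO$ with integer coefficients, so $t_Z$ is defined. For each $n$, the class of $s_n(Z)-(\deg Z)\infty$ is the Heegner point in $J_0(p^n)(F)$.

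Let $f$ be a newform of level $p^n$ with $n\geq2$, and let $y_f$ be the image of this point in the quotient $A_f$ of $J_0(p^n)$. By Proposition~\ref{log} we have $t_Z(f)=\log_f(y_f)$. By the Gross--Zagier formula \cite[Theorem I.6.3]{GZ}, $y_f$ is torsion if and only if $L'(f/F,1)=0$. If $f$ is exceptional, then $L(f,s)$ has at least a double zero at $s=1$, so $t_Z(f)=0$.

On the other hand $y_g$ has infinite order. We claim that $\log_g(y_g)\neq0$; arguments of this kind go back to Bertrand. Suppose that $\log_g(y_g)=0$. The $p$-adic analytic subgroup theorem \cite{FP} then gives a nonzero abelian subvariety of $A_g$ over $\Qb$ on which $g\,dq/q$ vanishes. This differential is a Hecke eigenvector, so we may enlarge the subvariety until it is Hecke stable. The Hecke field of $g$ is totally real, and hence each of its embeddings occurs in the tangent space of the subvariety. Thus $g\,dq/q$ does not vanish on it, a contradiction.

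We conclude that $t_Z(g)\neq0$. Now take $b=st_Z$, with $s$ as in Lemma~\ref{noneis}.
\end{proof}

\begin{proposition}\label{small}
There is a nonzero $\delta\in\Lambda_1$ such that $\delta x_0\in\bb H$.
\end{proposition}

\begin{proof}
The $\Lambda_1$-module $H/\bb H$ is finitely generated. If it is not torsion, then it has a nonzero map to $\Lambda_1$, and hence a nonzero $\Lambda$-linear map to $\Hom_{\Lambda_1}(\Lambda,\Lambda_1)\simeq\Lambda$. So it is enough to show that every $\Lambda$-linear map $\nu\colon H\to\Lambda$ that kills $\bb H$ is zero.

Let $s\in I$, and take $W=\Qb_p[T\backslash G_m]$. If $L(g,1)=0$, then the integrals from $0$ to $i\infty$ of $g$ and of all its lifts to level $p^{2m}$ vanish, so the winding element has zero $g$-component (cf.\ \cite[\S4]{BG}). Therefore $s(T\otimes x_0)\in M(W)$ is a sum of eigenvectors belonging to newforms $g$ of level at least $p^2$ with $L(g,1)\neq0$. By Proposition~\ref{heegner} these eigenvectors lie in $\bb M(W)$, which $\nu_W$ kills. As this holds for every $m$, the measure $\nu(sx_0)$ on $G$ has zero image on $T\backslash G$.

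Now let $j$ be odd. The vector $(XY)^j\in V_j$ is fixed by $T$, so its orbit map is a continuous function on $T\backslash G$. Integrating this function against $\nu(sx_0)$ gives
\[
\nu_{V_j}\bigl(s((XY)^j\otimes x_0)\bigr)=0\qquad\text{for all }s\in I .
\]
By \S\ref{ES}(c) and Lemma~\ref{levelone}, the vector $(XY)^j\otimes x_0$ has a nonzero component on every eigenline of $M(V_j)\otimes\Qb_p$. The characters of these lines are distinct, and by Lemma~\ref{noneis} none of them kills $I$. So the vectors $s((XY)^j\otimes x_0)$ span the whole space, and $\nu_{V_j}=0$. In other words $\nu(x_0)$ annihilates $V_j$. Lemma~\ref{odd} now shows that $\nu=0$.
\end{proof}

\subsection{}
We can now show that a small divisor is detected by the forms with nonzero central value.

\begin{theorem}\label{key}
There is an integer $m_0\geq4$, depending only on $p$, with the following property. Let $m\geq m_0$, and let $Z$ be a divisor on $\OOO$ whose support has at most $p^{2m-7}/6$ points. Suppose that $Z(F_f)=0$ for every newform $f$ of level $p^{2m}$ with $L(f,1)\neq0$. Then $Z^\flat=0$.
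\end{theorem}

\begin{proof}
Assume that $Z^\flat\neq0$. After scaling $Z$ by a power of $p$ we have $Z^\flat(V)=\ZZ_p$. Put $t=t_Z$. In this proof, implied constants depend only on $p$.

Let $\psi\in\Psi_m$. By Lemma~\ref{types}, a newform $f$ occurring in $M(\sigma_\psi)$ has level $p^{2m}$, and either it is exceptional or $L(f,1)\neq0$. In the first case $\bb$ vanishes at $f$, and in the second case $t(f)=0$. Since $\bb$ also kills the Eisenstein part, the ideal $t\bb$ annihilates $M(\sigma_\psi)$.

Let $\delta$ be as in Proposition~\ref{small}, and write $\delta=p^a\delta_0$ with $\delta_0\in\Lambda_1\smallsetminus p\Lambda_1$. Let $\nu\colon H\to\Lambda$ be any $\Lambda$-linear map. We have $\delta tx_0\in t\bb H$, so $\delta\,\nu(tx_0)$ annihilates every $\sigma_\psi$. These representations have characteristic zero, so $\delta_0\,\nu(tx_0)$ annihilates them too. The leading term of $\delta_0$ in $\gr\Omega$ is a nonzero polynomial, hence not a zero divisor. By Proposition~\ref{deep},
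\[
\nu(tx_0)\bmod p\ \in\ \mm^{\,p^{m-1}/5-O(1)} .
\]
Apply this to the coordinates of the embedding $H/pH\subset\Omega^r$ of Lemma~\ref{embed}. The Artin--Rees lemma holds for $\Omega$, because $\Omega$ is complete and $\gr\Omega$ is Noetherian. It shows that $tx_0$ lies in $\mm^{\,p^{m-1}/5-O(1)}(H/pH)$.

As $p\geq5$, this exponent exceeds $3p^{m-3}$ once $m$ is large. By \S\ref{graded}, $tx_0$ then has zero image in $M(\FF_p[G_{m-2}])$. The image of $x_0$ generates this module over $\Lambda$, so $t$ annihilates it.

Put $n=2m-4$. By \S\ref{ES}(a), $t$ kills the plus part of $H_1(X_0(p^n),\mathrm{cusps};\FF_p)$, and hence the plus part of $H_1(X_0(p^n),\FF_p)$. The minus part is dual to the plus part under the intersection pairing, for which $t$ is self-adjoint. So $t$ annihilates $J_0(p^n)[p]$, contrary to Proposition~\ref{primitive}.
\end{proof}

\section{Cyclic isogenies}\label{isogenies}

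\subsection{}
We need two local lemmas. Let $\QQ_p^t$ be the maximal tamely ramified extension of $\QQ_p$. For a finite extension $L/\QQ_p$ with ramification index $e(L)$, put $w(L)=[L\QQ_p^t:\QQ_p^t]$. This is the $p$-part of $e(L)$. If $j(E)\in\OOO$, we call a cyclic subgroup of $E$ of $p$-power order \emph{\'etale} when it meets the canonical subgroup $C_1$ trivially.

\begin{lemma}\label{lines}
Let $E$ be an elliptic curve with $j(E)\in\OOO$ over a finite extension $L'$ of $\QQ_p^t$. Suppose that $E$ has two $L'$-rational \'etale subgroups of order $p^k$ with trivial intersection. Then $p^{k-1}\leq[L':\QQ_p^t]$.
\end{lemma}

\begin{proof}
Since $p\geq5$, the curve has good or split multiplicative reduction over $L'$. The residue field is algebraically closed, so Galois acts trivially on $E[p^k]/C_k$. It therefore acts trivially on both subgroups, and these generate $E[p^k]$. By the Weil pairing, $L'$ contains the $p^k$th roots of unity.
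\end{proof}

\begin{lemma}\label{supersingular}
Let $E$ be an elliptic curve with potentially supersingular reduction over a finite extension $L$ of $\QQ_p$. If $E$ has an $L$-rational cyclic subgroup of order $p^n$, then $p^{n-2}\leq12\,e(L)\,w(L)$.
\end{lemma}

\begin{proof}
We may assume $n\geq2$. The curve has good reduction over a tame extension of $L$, whose absolute ramification index $e$ is at most $12e(L)$ and has $p$-part $w(L)$. Let $v$ be the valuation with $v(p)=e$. The curve and its subgroup give a homomorphism from the ring $R$ of \eqref{KM} to a discrete valuation ring with normalized valuation $v$. As $R$ is regular, $p$ is a unit multiple in $R$ of the product appearing in \eqref{KM}. Hence
\begin{equation}\label{sum}
e=\sum_{a+b=n}c_{\min(a,b)}\,v(g_{a,b}).
\end{equation}
By symmetry we may assume that $\alpha=v(x)$ and $\beta=v(y)$ satisfy $1\leq\alpha\leq\beta\leq\infty$. Let $i\geq0$ be the least integer with $p^{n-2i}\alpha\leq\beta$, so that $i\leq\lceil n/2\rceil$. If $i=0$, then $e\geq v(g_{n,0})\geq p^n$.

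Suppose that $i\geq1$. The terms of \eqref{sum} with $b<i$ add up to $p^{i-1}\beta$. The terms with $a<b$ add up to $p^{\lceil n/2\rceil-1}\alpha$. The remaining terms have coefficients divisible by $p^{i-1}$. So $p^{i-1}$ divides $e$, and $p^{i-1}\leq w(L)$. Finally
\[
e\geq p^{i-1}\beta\geq p^{n-i-1}\geq p^{n-2}/w(L).\qedhere
\]
\end{proof}

\subsection{}
For a number field $K$, let $w(K)$ be the maximum of $w(K_v)$ over the places $v$ above $p$. Thus $w(K)=1$ exactly when $K$ is at most tamely ramified at $p$.

\begin{theorem}\label{main}
For every prime $p\geq5$ there is a constant $C_p$ with the following property. Let $K$ be a number field, and let $E/K$ be an elliptic curve without CM. If $E$ has a $K$-rational cyclic subgroup of order $p^n$, then
\[
p^n\leq C_p\,w(K)^4\,[K:\QQ].
\]
\end{theorem}

\begin{proof}
Write $d=[K:\QQ]$ and $w=w(K)=p^{s-1}$. Suppose that the inequality fails. If $C_p$ is large enough, then
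\begin{equation}\label{large}
n-4s-2\geq2m_0\qquad\text{and}\qquad d\leq p^{n-4s-9}/6 .
\end{equation}
Factor the isogeny into a chain of $n$ isogenies of degree $p$, all defined over $K$.

\emph{Step 1: the chain at $p$.} Let $\sigma\colon K\to\Qb_p$ be an embedding. By Lemma~\ref{supersingular} and \eqref{large}, it takes the $j$-invariants of the chain into $\OOO$. Call a step of the chain \emph{forward} if its kernel is canonical, and \emph{backward} otherwise. The dual of a backward step has canonical kernel. As the chain is cyclic, a backward step is therefore never followed by a forward one. So the chain consists of $a$ forward steps followed by $b$ backward steps, for some $a+b=n$.

The curve at the turning point has two rational \'etale subgroups, of orders $p^a$ and $p^b$, with trivial intersection. By Lemma~\ref{lines} we get $\min(a,b)\leq s$. Now delete $s$ steps at each end of the chain. We obtain
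\[
E_0\longrightarrow E_1\longrightarrow\cdots\longrightarrow E_N,\qquad N=n-2s,
\]
and under each $\sigma$ the steps of this chain are all forward or all backward. Let $\Sigma^+$ and $\Sigma^-$ be the corresponding sets of embeddings. They are stable under $\mathrm{Gal}(\Qb_p/\QQ_p)$, so
\[
A=\sum_{\sigma\in\Sigma^+}[\sigma j(E_0)],\qquad B=\sum_{\sigma\in\Sigma^-}[\sigma j(E_N)]
\]
are divisors on $\OOO$. Reversing the chain if necessary, we may assume that $A\neq0$.

\emph{Step 2: the global relation.} Let $a,b\geq0$ be integers such that $a+b\leq2s+2$ and $N-a-b=2m$ is even. We claim that
\begin{equation}\label{relation}
Z=\varphi_*^aA-\varphi_*^bB\qquad\text{satisfies}\qquad Z^\flat=0 .
\end{equation}
The isogeny $E_a\to E_{N-b}$ is a point $\xi\in X_0(p^{2m})(K)$, and $D=\sum_\sigma(\sigma\xi-\infty)$ defines a point of $J_0(p^{2m})(\QQ)$. If $\sigma\in\Sigma^+$, then $\sigma\xi$ is the image under $s_{2m}$ of $\varphi^a(\sigma j(E_0))$. If $\sigma\in\Sigma^-$, then $\sigma\xi$ is the Fricke involute of the image under $s_{2m}$ of $\varphi^b(\sigma j(E_N))$.

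Let $f$ be a newform of level $p^{2m}$ with $L(f,1)\neq0$. Then the Fricke involution acts on $f\,dq/q$ by $-1$. Moreover $A_f(\QQ)$ is finite by Kolyvagin and Logachev \cite{KL}, so $\log_f$ vanishes on $D$ and on the difference of the cusps $0$ and $\infty$. Proposition~\ref{log} now gives
\[
0=\log_f(D)=Z(F_f).
\]
The support of $Z$ has at most $d$ points, and $2m\geq n-4s-2$. By \eqref{large}, Theorem~\ref{key} applies and proves the claim.

\emph{Step 3: the contradiction.} Put $k=2s$. For $0\leq a<k$, choose $b\in\{0,1\}$ with $N-a-b$ even. Applying \eqref{relation} to $(a,b)$ and to $(a+2,b)$, we find
\begin{equation}\label{difference}
(\varphi_*^aA-\varphi_*^{a+2}A)^\flat=0 .
\end{equation}

Fix a point of the support of $A$, and consider its orbit under taking images and preimages by $\varphi$. This orbit contains no periodic point, since such a point would have CM. So there is an integer-valued function $\lambda$ on the orbit with $\lambda(\varphi(y))=\lambda(y)+1$. The operation $Z\mapsto Z^\flat$ respects the decomposition of a divisor by orbits and by values of $\lambda$.

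Let $\lambda_0$ be the least value of $\lambda$ on the support of $A$ in our orbit, and let $A_0\neq0$ be the part of $A$ where this value is attained. The part of $\varphi_*^aA-\varphi_*^{a+2}A$ with $\lambda=\lambda_0+a$ is $\varphi_*^aA_0$. So \eqref{difference} gives $\varphi_*^aA_0=p^{-1}\varphi^*\varphi_*^{a+1}A_0$ for $0\leq a<k$, and hence
\[
A_0=p^{-k}(\varphi^k)^*\varphi^k_*A_0 .
\]
In particular the support of $A$ contains a whole fiber $\varphi^{-k}(y)$.

Let $E'$ be a curve with $j(E')=y$. The fiber consists of the numbers $j(E'/C)$, where $C$ runs over the \'etale subgroups of order $p^k$. Choose two such subgroups $C,C'$ with trivial intersection, and let $L'$ be the field generated over $\QQ_p^t$ by $j(E'/C)$ and $j(E'/C')$. Both numbers are conjugates of $j(E_0)\in K$, so $[L':\QQ_p^t]\leq w^2$. We have $y\in L'$, so we may take $E'$ to be defined over $L'$. Since $E'$ has no CM, a cyclic subgroup of order $p^k$ is determined by the $j$-invariant of its quotient. Thus $C$ and $C'$ are rational over $L'$. Lemma~\ref{lines} gives $p^{2s-1}\leq w^2=p^{2s-2}$, which is absurd.
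\end{proof}

\begin{corollary}\label{torsion}
For every prime $p\geq5$ there is a constant $C'_p$ such that
\[
\#E(K)[p^\infty]\leq C'_p\,[K:\QQ]
\]
for every number field $K$ that is at most tamely ramified at $p$ and every elliptic curve $E/K$.
\end{corollary}

\begin{proof}
Write $E(K)[p^\infty]\simeq\ZZ/p^a\times\ZZ/p^n$ with $a\leq n$. The field $K$ contains no primitive $p^2$th root of unity, so $a\leq1$. If $E$ has no CM, apply Theorem~\ref{main}. If $E$ has CM, then $p^{n-1}(p-1)\leq6[K:\QQ]$ by \cite{Silverberg}.
\end{proof}

\begin{remark}\label{sharp}
For tame fields, Theorem~\ref{main} is sharp up to the constant. Let $g$ be the genus of $X_0(p^n)$, and choose $k\in\{2g+1,2g+2\}$ prime to $p$. Then $k\leq p^n$. By Riemann--Roch there is a function $u$ over $\QQ$ with polar divisor $k\cdot\infty$. In a small $p$-adic disc about $\infty$ we can write $u=cz^{-k}$, where $c\in\QQ^\times$ and $z$ is an analytic parameter defined over $\QQ_p$.

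For $t\in\QQ$ of large $p$-adic absolute value, all $k$ solutions of $u=t$ lie in this disc, and so they are defined over $\QQ_p^t$. There are only finitely many CM points of degree at most $k$. Hence some curve without CM has a cyclic subgroup of order $p^n$ that is rational over a field $K$ with $w(K)=1$ and $[K:\QQ]\leq p^n$.
\end{remark}

\begin{remark}
The dependence on $w(K)$ enters only in \S\ref{isogenies}. In the presence of wild ramification, a point of small degree can meet the inner components or the supersingular points of the special fiber of $X_0(p^n)$, and Proposition~\ref{log} does not describe its logarithm there.
\end{remark}

\end{document}
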